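# Adaptive asymptotically efficient drift estimation for multidimensional diffusions at every sampling frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact asymptotic minimax quadratic risk for estimating the periodic drift of a discretely observed diffusion in $\mathbb R^d$ with unit diffusion matrix, and we attain it by one procedure that does not know the smoothness. The dimension is arbitrary, the drift need not be a gradient, and the sampling step may be fixed or tend to zero at any speed. In particular, the drift is identifiable for every fixed step. For $d\ge2$ and a fixed step, the minimax risk on a Sobolev ball of order $k>2+d/2$ is of order $n^{-2k/(2k+d+4)}$. Discretization leaves the Pinsker constant unchanged if and only if the step is $o(T^{-2/(2k+d)})$, where $T$ is the observation time.

## 1 Introduction

We consider estimation of the drift in the model
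$$dX_t=S(X_t)\,dt+dW_t,\qquad X_0=0,\tag{1.1}$$
from the observations $X_\Delta,\dots,X_{n\Delta}\in\mathbb R^d$. Here $W$ is a standard Brownian motion, $S:\mathbb R^d\to\mathbb R^d$ is an unknown $\mathbb Z^d$-periodic vector field, and $T=n\Delta\to\infty$. We write $\mu_S$ for the invariant density of $X$ modulo $\mathbb Z^d$.

Galtchouk, Pergamenshchikov, 2008a, studied the regression $y_j=S(x_j)+g(x_j,S)\epsilon_j$, whose noise level depends on the unknown function. Extending Pinsker, 1980, and Efromovich, Pinsker, 1996, they showed that model selection attains the sharp constant
$$\big((2k+1)r\big)^{\frac1{2k+1}}\Big(\frac{k\,\varsigma(S)}{\pi(k+1)}\Big)^{\frac{2k}{2k+1}},\qquad \varsigma(S)=\int g^2(x,S)\,dx.\tag{1.2}$$
A principal application of that theory, and of the oracle inequality in Galtchouk, Pergamenshchikov, 2008b, is drift estimation. Local averages of the increments of a diffusion obey such a regression, with $g^2$ proportional to $1/\mu_S$. The same authors carried out this program for a scalar continuous record in 2011 and for rapidly sampled data in 2022. Sharp adaptive results for continuous records are also due to Dalalyan, 2005, and Strauch, 2015. Nickl, Ray, 2020, study the periodic model (1.1) with a continuous record.

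The reduction to regression neglects the motion between observations. It therefore needs $\Delta\to0$ at a prescribed speed, as do the optimal rates of Hoffmann, 1999, and Comte, Genon-Catalot, Rozenholc, 2007.

For fixed $\Delta$ one faces a nonlinear inverse problem. In dimension one, Gobet, Hoffmann, Reiss, 2004, found the minimax rates, building on the spectral method of Hansen, Scheinkman, Touzi, 1998. In higher dimensions Nickl, 2024, proved identifiability and consistency for reversible diffusions in divergence form. Without reversibility even identifiability is in question, because different generators can have the same exponential (Phillips, 1973). To our knowledge, no sharp constant was known for fixed or slowly decreasing $\Delta$, and for a general drift in dimension $d\ge2$ the rate was unknown as well.

The purpose of this paper is to settle these questions for (1.1). Two analytic facts are central.

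- Positive eigenfunctions of the generator that grow exponentially have real eigenvalues, so they are not subject to aliasing. For large growth rates their gradients span $\mathbb R^d$ at every point.
- After a normalization that treats gradient and divergence-free fields differently, the Fisher information is boundedly invertible and nearly banded in the Fourier basis, uniformly in $\Delta$.

The paper is organized as follows. Section 2 constructs the procedure, Section 3 gives the conditions, and Section 4 states the results. Sections 5 and 6 treat the upper and lower bounds, and Section 7 computes the constant. Section 8 concludes. The remaining proofs are in Section 9 and the Appendix.

## 2 Adaptive procedure

Put $\varepsilon=\sqrt\Delta$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. For $\xi\in2\pi\mathbb Z^d$ choose an orthonormal frame of $\mathbb R^d$, the same for $\pm\xi$, whose first vector is parallel to $\xi$. For $a=(\xi_a,\mathsf e_a)$, with $\mathsf e_a$ in the frame of $\xi_a$, set
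$$\phi_a(x)=(\cos\xi_a\cdot x+\sin\xi_a\cdot x)\,\mathsf e_a,\qquad
q_a=\begin{cases}\langle\varepsilon\xi_a\rangle^{-1},&\mathsf e_a\parallel\xi_a,\\ \langle\varepsilon\xi_a\rangle^{-2},&\mathsf e_a\perp\xi_a.\end{cases}$$
The $\phi_a$ form an orthonormal basis of $L_2([0,1]^d;\mathbb R^d)$, whose norm is denoted by $\|\cdot\|$. For $h=\sum h_a\phi_a$ define
$$\|h\|_{H^k}^2=\sum_a\langle\xi_a\rangle^{2k}h_a^2,\qquad W^k_r=\{h:\|h\|_{H^k}^2\le r\},\qquad \|h\|_*=\sup_aq_a|h_a|.$$
Fix an ambient ball $\mathcal K=W^{k_0}_{r_0}$ with $k_0>2+d/2$. Remark 4.1 removes the need to know it.

Let $Z_j=(X_{j\Delta}-X_{(j-1)\Delta})/\varepsilon$. Write its density given $X_{(j-1)\Delta}=x$ as $\rho_S(x,z)\varphi(z)$, where $\varphi$ is the standard Gaussian density. We abbreviate
$$\iint F=\int_{[0,1]^d}\int_{\mathbb R^d}F(x,z)\varphi(z)\,dz\,dx.$$
Let $\dot\rho_S[h]$ be the derivative of $\rho_S$ in the direction $h$. The Fisher information per unit time is
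$$\mathbf I_S(h)=\Delta^{-1}\iint\mu_S\,\dot\rho_S[h]^2/\rho_S.$$
We normalize it by setting
$$f_{a,S}=\frac{\dot\rho_S[\phi_a]}{\varepsilon q_a},\qquad(\mathbf J_S)_{ab}=\iint\frac{\mu_Sf_{a,S}f_{b,S}}{\rho_S},\qquad g_{a,S}=\sum_b(\mathbf J_S^{-1})_{ab}\frac{f_{b,S}}{\rho_S}.$$
Theorem 4.1 and Lemmas 5.1 and 5.3 justify the last definition. Given $\tilde S\in\mathcal K$ and a stretch $E$ of consecutive indices, the one-step estimator of $S_a$ is
$$\hat\theta_a(\tilde S,E)=\tilde S_a+\frac1{\varepsilon q_a|E|}\sum_{j\in E}g_{a,\tilde S}(X_{(j-1)\Delta},Z_j).\tag{2.1}$$

Let $L=\lceil\ln T\rceil$. Cut $\{1,\dots,n\}$ into successive stretches $E_0,\dots,E_{L+2}$. All have length $\lfloor n/L^2\rfloor$, except $E_{L+1}$, which takes the remaining indices. All minimizers below are chosen measurably.

**Step 1.** Enumerate, independently of $\Delta$, the functions
$$F_l(x,z)=\Delta^{-1}e^{i\xi\cdot x}(e^{i\varepsilon\eta\cdot z}-1),\qquad(\xi,\eta)\in2\pi\mathbb Z^d\times\mathbb Q^d.$$
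Put $m_l(S,\Delta)=\iint F_l\mu_S\rho_S$, and let $\hat m_l$ be the average of $F_l(X_{(j-1)\Delta},Z_j)$ over $E_0$. Let $S^{(0)}$ minimize $\sum_l2^{-l}\min(1,|\hat m_l-m_l(S',\Delta)|)$ over $S'\in\mathcal K$.

**Step 2.** For $i=1,\dots,L$, let $S^{(i)}$ minimize
$$\max_{\langle\xi_a\rangle<e^L}q_a\,|S'_a-\hat\theta_a(S^{(i-1)},E_i)|$$
over $S'\in\mathcal K$. Put $\hat\theta=\hat\theta(S^{(L)},E_{L+1})$ and $\check\theta=\hat\theta(S^{(L)},E_{L+2})$.

**Step 3.** For $1\le l\le L^2$ define
$$B_l=\{a:e^{(l-1)/L}\le\langle\xi_a\rangle<e^{l/L}\},\qquad V_l=T^{-1}\sum_{a\in B_l}q_a^{-2}.$$
Let $\Lambda$ be the set of real weight sequences that are constant on each shell $B_l$ and vanish outside the shells. Let $\hat\lambda\in\Lambda$ minimize
$$\sum_a\lambda_a^2\hat\theta_a^2-2\sum_a\lambda_a\hat\theta_a\check\theta_a+\frac1L\sum_{l:\,\lambda|_{B_l}\ne0}V_l,$$
and set
$$\hat S_*=\sum_a\hat\lambda_a\hat\theta_a\phi_a.\tag{2.2}$$

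**Remark 2.1.** The small penalty follows Galtchouk, Pergamenshchikov, 2008a. Weakly geometric blocks are used as in Cavalier, Tsybakov, 2002, and (2.1) is Le Cam's one-step correction.

## 3 Conditions

We impose two conditions.

**H₁)** $T\to\infty$ and $0<\Delta=\Delta_T\le\bar\Delta$, where $\bar\Delta$ is any finite number.

**H₂)** $S$ belongs to $\mathcal W=S^\circ+W^k_r\subset\mathcal K$, where $k\ge k_0$, $r>0$ and $S^\circ\in H^k$ are unknown.

Fix $\alpha\in(0,1)$ with $2+\alpha<k_0-d/2$, and put $|h|_{\mathcal A}=\sum_a\langle\xi_a\rangle^{2+\alpha}|h_a|$. The set $\mathcal K$ is compact in this norm and bounded in $C^{2,\alpha}$.

Positive constants $c,C$ may change from line to line. They may depend on $d$, $\bar\Delta$, $\mathcal K$ and, when it is involved, $\mathcal W$. They never depend on $S$, $T$, $\Delta$ or $a$. Splitting the sum into low and high frequencies gives
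$$|S-S'|_{\mathcal A}\le C\|S-S'\|_*^{c},\qquad S,S'\in\mathcal K.\tag{3.1}$$

Let $\mathcal L=\frac12\nabla^2+S\cdot\nabla$ be the generator, with $\nabla^2$ the Laplacian, and let $P_t$ be its semigroup. We use the following standard consequences of elliptic regularity, Doeblin's condition and the Poincaré inequality on the torus. Uniformly over drifts in a bounded subset of $C^{2,\alpha}$, the invariant density is bounded away from zero and bounded in $C^3$, and for periodic $G$
$$\Big\|P_tG-\int G\mu_S\Big\|\le Ce^{-ct}\|G\|\tag{3.2}$$
in both the $L_2$ norm and the uniform norm. On $\mathcal K$ we also have $\|\mu_S\|_{H^{k_0}}\le C$ and $\int|\mu_S-\mu_{S'}|\le C\|S-S'\|_\infty$.

## 4 Main results

**Theorem 4.1.** *(i) For every $\Delta>0$, the transition kernel $P_\Delta$ on $\mathbb R^d$ determines $S\in\mathcal K$.*

*(ii) For all $S\in\mathcal K$, $0<\Delta\le\bar\Delta$ and trigonometric polynomials $h$,*
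$$c\sum_aq_a^2h_a^2\le\mathbf I_S(h)\le C\sum_aq_a^2h_a^2.$$
*Equivalently, $c\le\mathbf J_S\le C$ as an operator on $\ell_2$.*

Thus the information bound for the coefficient $S_a$ is
$$v_a(S)=\sup_h\frac{h_a^2}{\mathbf I_S(h)}=q_a^{-2}(\mathbf J_S^{-1})_{aa}\asymp q_a^{-2}.$$
Let $\mathcal R(\hat S,S)=\mathbf E_S\|\hat S-S\|^2$, and let $S_B$ denote the vector $(S_a)_{a\in B}$.

**Theorem 4.2.** *For every $\nu>0$, all sufficiently large $T$, all $\Delta\le\bar\Delta$ and all $S\in\mathcal K$,*
$$\mathcal R(\hat S_*,S)\le\Big(1+\frac CL\Big)\min_{\lambda\in\Lambda}\sum_a\Big[(1-\lambda_a)^2S_a^2+\frac{\lambda_a^2v_a(S)}T\Big]+3\sum_l\min\Big(|S_{B_l}|^2,\frac{V_l}L\Big)+C_\nu T^{\nu-1}.$$

Define
$$\gamma_T(S)=\min_{\omega>0}\Big\{r\omega^{-2k}+\frac1T\sum_av_a(S)\big(1-\langle\xi_a\rangle^k\omega^{-k}\big)_+^2\Big\}.\tag{4.1}$$
Put $\iota=\min(d,2)$. The second term in (4.1) is of order $\omega^d\langle\varepsilon\omega\rangle^{2\iota}/T$ for large $\omega$. Hence the minimizer $\omega$ satisfies
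$$\gamma_T(S)\asymp\omega^{-2k}\asymp\frac{\omega^d\langle\varepsilon\omega\rangle^{2\iota}}T\asymp T^{-\frac{2k}{2k+d}}+\Big(\frac{\Delta^\iota}T\Big)^{\frac{2k}{2k+d+2\iota}}.\tag{4.2}$$

**Theorem 4.3.** *Under H₁) and H₂),*
$$\limsup_{T\to\infty}\ \sup_{S\in\mathcal W}\frac{\mathcal R(\hat S_*,S)}{\gamma_T(S)}\le1.$$

**Theorem 4.4.** *Under H₁) and H₂), for every $\delta>0$,*
$$\liminf_{T\to\infty}\ \inf_{\hat S}\ \sup_{S\in\mathcal W,\ \|S-S^\circ\|\le\delta}\frac{\mathcal R(\hat S,S)}{\gamma_T(S)}\ge1,$$
*where the infimum is over all estimators.*

**Remark 4.1.** Use the ambient ball with $(k_0,r_0)=(2+d/2+1/i,\ i)$, and let $i=i(T)\to\infty$ slowly enough. By a diagonal argument, Theorem 4.2 remains true with leading factor $1+o(1)$ and last term $T^{o(1)-1}$. Theorem 4.3 then holds for one procedure and all $k>2+d/2$, $r>0$ and $S^\circ\in H^k$.

We now make $\gamma_T$ explicit. Put $\varsigma(S)=\int_{[0,1]^d}\mu_S^{-1}$ and
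$$I_\perp(u)=\int_0^1\!\!\int_0^1e^{-u(s+t-2st)/2}\,ds\,dt,\qquad I_\parallel(u)=\int_0^1\!\!\int_0^1(1+ust)\,e^{-u(s+t-2st)/2}\,ds\,dt.$$
Both equal $1$ at $u=0$. As $u\to\infty$, the corners $(0,0)$ and $(1,1)$ give $I_\perp\sim8/u^2$ and $I_\parallel\sim4/u$.

Let $p(x,y)$ be the density of $P_\Delta$. For the process started from $\mu_S$, with conditioning modulo $\mathbb Z^d$, set
$$\Gamma(x)=\operatorname{Cov}\big(\nabla_x\ln p(X_0,X_\Delta)\mid X_0=x\big)+\operatorname{Cov}\big(\nabla_y\ln p(X_0,X_\Delta)\mid X_\Delta=x\big).$$
Let $\Gamma_\xi(x)$ be the restriction of this quadratic form to $\xi^\perp$.

**Theorem 4.5.** *For fixed $S\in\mathcal K$,*
$$\gamma_T(S)\sim\min_{\omega>0}\Big\{r\omega^{-2k}+\frac1{(2\pi)^dT}\int_{\mathbb R^d}\Psi(\xi)\big(1-|\xi/\omega|^k\big)_+^2\,d\xi\Big\}\tag{4.3}$$
*in each of the following cases.*

*(a) $\Delta\to0$ at any speed, and*
$$\Psi(\xi)=\varsigma(S)\Big(\frac1{I_\parallel(\Delta|\xi|^2)}+\frac{d-1}{I_\perp(\Delta|\xi|^2)}\Big).$$

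*(b) $\Delta$ is fixed, $S\in C^\infty$, and*
$$\Psi(\xi)=\frac{\Delta\xi^2}4\,\varsigma(S)\quad(d=1),\qquad\Psi(\xi)=\frac{\Delta|\xi|^4}4\int_{[0,1]^d}\frac{\operatorname{tr}\Gamma_\xi(x)^{-1}}{\mu_S(x)}\,dx\quad(d\ge2).$$

If $\Psi$ is homogeneous of degree $D-d$ and $A=(2\pi)^{-d}\int_{|\xi|\le1}\Psi$, the minimum in (4.3) equals
$$\Big(\frac{(2k+D)r}D\Big)^{\frac D{2k+D}}\Big(\frac{kA}{(k+D)T}\Big)^{\frac{2k}{2k+D}}.\tag{4.4}$$
For a continuous record the information operator is multiplication by $\mu_S$, which corresponds to $\Psi\equiv d\,\varsigma(S)$. Denote the resulting value by $\gamma^0_T(S)$. For $d=1$ it is $T^{-2k/(2k+1)}$ times the constant (1.2).

**Corollary 4.6.** *We have $\gamma_T(S)\sim\gamma_T^0(S)$ if and only if $\Delta T^{2/(2k+d)}\to0$.*

## 5 Upper bound

We need five lemmas. The first three are proved in the Appendix and the other two in Section 9. Lemmas 5.1 and 5.2 do not use Theorem 4.1.

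**Lemma 5.1.** *For $S,S'\in\mathcal K$, each of $\rho_S$, $1/\rho_S$ and $|f_{a,S}|$ is at most $e^{C(1+|z|)}$, and*
$$|\rho_S-\rho_{S'}|+|f_{a,S}-f_{a,S'}|\le\varepsilon\,|S-S'|_{\mathcal A}\,e^{C(1+|z|)}.$$

For $U=(U_1,U_2,U_3)\in\mathcal K^3$ put
$$\mathbf J(U)_{ab}=\iint\mu_{U_1}f_{a,U_2}f_{b,U_3}/\rho_{U_2},$$
so that $\mathbf J_S=\mathbf J(S,S,S)$. Let $|||\cdot|||$ be the supremum of the absolute row and column sums of a matrix. It bounds the operator norms on $\ell_2$ and $\ell_\infty$.

**Lemma 5.2.** *There is an even sequence $\varkappa\ge0$, depending on $U$ and $\Delta$, such that*
$$|\mathbf J(U)_{ab}|\le\varkappa(\xi_a-\xi_b)+\varkappa(\xi_a+\xi_b),\qquad\sum_\eta\langle\eta\rangle^\alpha\varkappa(\eta)\le C.\tag{5.1}$$
*Moreover,*
$$|||\mathbf J(U)-\mathbf J(U')|||\le C\big(|U_1-U_1'|_{\mathcal A}+\varepsilon|U_2-U_2'|_{\mathcal A}+\varepsilon|U_3-U_3'|_{\mathcal A}\big)^c.\tag{5.2}$$

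Put $\operatorname{dist}(a,b)=\min_\pm|\xi_a\pm\xi_b|$.

**Lemma 5.3.** *We have $|||\mathbf J_S^{-1}|||\le C$. Let $\mathbf J_B$ be the principal submatrix of $\mathbf J_S$ on a set $B$. For $a\in B$,*
$$0\le(\mathbf J_S^{-1})_{aa}-(\mathbf J_B^{-1})_{aa},$$
*and this difference is at most $CM^{-2\alpha}$ if $B$ contains every $b$ with $\operatorname{dist}(a,b)\le M$.*

In the next lemma, expectations and moment norms $\|\cdot\|_{(p)}$ are conditional on the path before the stretch $E$. That path may determine $\tilde S$ and $u$.

**Lemma 5.4.** *Let $S,\tilde S\in\mathcal K$, $\delta=\|S-\tilde S\|_*$, $\tau=|E|\Delta\ge1$ and $p\ge4$. Then*
$$q_a\big(\hat\theta_a(\tilde S,E)-S_a\big)=\beta_a+R_a+M_a,$$
*where $|\beta_a|\le C\delta^{1+c}$, $\|R_a\|_{(p)}\le C_p\delta^c\tau^{-1/2}$, $\mathbf EM_a=0$ and*
$$\tau\,\mathbf EM_a^2\le q_a^2v_a(S)+C(\delta^c+\tau^{-1}).\tag{5.3}$$
*For a unit vector $u$ with $N$ nonzero coordinates,*
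$$\Big\|\sum_au_aM_a\Big\|_{(p)}\le C_p\tau^{-1/2}\big(1+\sqrt N(\delta^c+\tau^{-1/4})\big).\tag{5.4}$$

**Lemma 5.5.** *For all $\nu,A>0$, uniformly in $S\in\mathcal K$ and $\Delta\le\bar\Delta$,*
$$\mathbf P_S\big(\|S^{(L)}-S\|_*>T^{\nu-1/2}\big)=O(T^{-A}).$$

**Proof of Theorem 4.2.** Let $u_l=\hat\theta_{B_l}/|\hat\theta_{B_l}|$, with $0/0=0$, and put $t_l^2=V_l/L$. On $B_l$ the coefficient vector of $\hat S_*$ is
$$(u_l\cdot\check\theta_{B_l})\,\mathbf 1\{|u_l\cdot\check\theta_{B_l}|>t_l\}\,u_l.$$
By Lemma 5.4, the risk conditional on the stretches $E_0,\dots,E_L$ is always at most $T^C$. By Lemma 5.5 we may therefore condition on these stretches and assume $\delta=\|S^{(L)}-S\|_*\le T^{\nu-1/2}$. For small $\nu$ this gives $\delta^{1+c}\le T^{-1/2-c'}$ with $c'>0$.

Put $D_l=u_l\cdot(\check\theta_{B_l}-S_{B_l})$. Split the error on $B_l$ into its components orthogonal and parallel to $u_l$. If $|D_l|\le t_l/2$, the parallel component has length at most $\frac32\min(|S_{B_l}|,t_l)$. Otherwise it has length at most $3|D_l|$. Hence the loss on $B_l$ is at most
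$$\min_{s\in\mathbb R}|s\hat\theta_{B_l}-S_{B_l}|^2+3\min(|S_{B_l}|^2,t_l^2)+9D_l^2\mathbf 1\{|D_l|>t_l/2\}.\tag{5.5}$$

The stretch $E_{L+1}$ has duration at least $(1-C/L)T$. Use Lemma 5.4, and separate $\beta_a+R_a$ by $(x+y)^2\le(1+1/L)x^2+(1+L)y^2$. For deterministic $s$ we get
$$\mathbf E(s\hat\theta_a-S_a)^2\le(1+C/L)\big[(1-s)^2S_a^2+s^2v_a(S)/T\big].$$
This handles the first term of (5.5).

For the last term let $N_l=|B_l|\ge1$. Since $\max_{B_l}q_a^{-2}\le CTV_l/N_l$, Lemma 5.4 on $E_{L+2}$ gives
$$\|D_l\|_{(p)}\le C_pL\sqrt{V_l}\,(N_l^{-1/2}+T^{-c}).$$
If $N_l\ge T^\nu$, Markov's inequality with large $p$ makes the expectation of the last term $O(T^{-2})$. If $N_l<T^\nu$, counting frequencies on one axis shows that the shell has radius at most $CLT^\nu$. Then $\mathbf ED_l^2\le CL^2V_l\le CL^6T^{5\nu-1}$. Summing over the $L^2$ shells and renaming $\nu$ completes the proof. ∎

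**Proof of Theorem 4.3.** Let $\omega$ minimize (4.1), and put $\lambda_a^*=(1-\langle\xi_a\rangle^k\omega^{-k})_+$. Take $\lambda=1$ on the shells that meet $\{\langle\xi_a\rangle\le\omega/L\}$, and $\lambda=\max_{B_l}\lambda^*_a$ on each other shell. Then $\lambda^*\le\lambda\le\lambda^*+C/L$, and $\lambda_a=0$ when $\langle\xi_a\rangle>2\omega$.

The norm of the bias is at most
$$\omega^{-k}\Big[\sqrt r+\Big(\sum_{\langle\xi_a\rangle>\omega/L}\langle\xi_a\rangle^{2k}(S_a^\circ)^2\Big)^{1/2}\Big]=\omega^{-k}(\sqrt r+o(1)).$$
By (4.2), the first term in Theorem 4.2 is therefore at most $(1+o(1))\gamma_T(S)$.

Splitting the second term at radius $K\omega$ bounds it by $C\gamma_T(S)(K^{d+4}/L+K^{-2k})$ for every $K\ge1$. So it is $o(\gamma_T(S))$. The third term is also $o(\gamma_T(S))$ when $\nu$ is small. All these estimates are uniform on $\mathcal W$. ∎

## 6 Lower bound

This section proves Theorem 4.4. Write $\mathbf J,v_a,\gamma_T,\omega,\lambda_a^*$ for the quantities at $S^\circ$, and put $s_a=\lambda_a^*/(1-\lambda_a^*)$. The first-order condition in (4.1) gives
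$$\frac1T\sum_a\langle\xi_a\rangle^{2k}v_as_a=r,\qquad\gamma_T=\frac1T\sum_av_a\lambda_a^*.\tag{6.1}$$

### 6.1 Parametric family

Fix a small $\eta>0$. Let $\zeta_a$ be independent centered variables with a common smooth compactly supported density, variance $1$, and Fisher information at most $1+\eta$. A smoothly truncated and rescaled Gaussian density will do. Constants in this subsection may depend on $\eta$.

Use the shells $B$ contained in $\{\eta\omega\le\langle\xi_a\rangle\le(1-\eta)\omega\}$. Together they contain $N\asymp\omega^d$ indices. Put $s_B=(1-\eta)\min_Bs_a$, and define $S=S^\circ+h$ by
$$(q_ah_a)_{a\in B}=\sqrt{s_B/T}\ \mathbf J_B^{-1/2}\zeta_B,$$
with $h_a=0$ for all other indices.

By (4.2), $\|h\|_{H^k}^2$ is a quadratic form in $\zeta$ with operator norm at most $C/N$. It is therefore bounded, and its variance is $O(1/N)$. Its mean is at most $(1-\eta)r$ by (6.1) and Lemma 5.3. Thus
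$$\mathbf P(S\notin\mathcal W)\to0.\tag{6.2}$$

Uniformly on the support of the prior, $\|h\|^2\le C\gamma_T$ and $|h|_{\mathcal A}\to0$. After enlarging $r_0$, this support lies in $\mathcal K$. By (5.2), $\mathbf J_S-\mathbf J\to0$ in operator norm on the support. Consequently $\gamma_T(S)/\gamma_T\to1$ uniformly there.

### 6.2 Bayes risk

The score of the sample is a sum of martingale differences. By Lemma 5.1 and (3.2), its information matrix in the coordinates $q_ah_a$ differs from the corresponding submatrix of $T\mathbf J_S$ by $O(1)$ in each entry. Since $N=o(T)$, its block on $B$ is at most $(1+o(1))T\mathbf J_B$. The information matrix of the prior on $B$ is at most $(1+\eta)T\mathbf J_B/s_B$.

The matrix van Trees inequality bounds the matrix of Bayes second moments of the error from below by the inverse of the sum of the averaged sample information and the prior information (see Gill, Levit, 1995). Apply it on each shell, conditionally on the parameters of the other shells. This gives
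$$\mathbf E\|\hat S-S\|^2\ge\frac{1-o(1)}{1+\eta}\sum_B\frac{s_B}{1+s_B}\sum_{a\in B}\frac{(\mathbf J_B^{-1})_{aa}}{Tq_a^2}.$$

Only a fraction $O(L^2/\omega)=o(1)$ of the indices lie within distance $L$ of a shell boundary. For the others, Lemma 5.3 gives $(\mathbf J_B^{-1})_{aa}=(1-o(1))q_a^2v_a$. Also $s_B/(1+s_B)\ge(1-\eta)\lambda_a^*-C/L$ for $a\in B$. The omitted frequencies contribute at most $C\eta\gamma_T$ to the second sum in (6.1). Hence
$$\mathbf E\|\hat S-S\|^2\ge(1-C\eta-o(1))\gamma_T,$$
with $C$ independent of $\eta$.

Finally, we may project $\hat S$ onto an $L_2$ ball of radius $O(\sqrt{\gamma_T})$ that contains the support of the prior. This does not increase the loss on the support. By (6.2), the event $S\notin\mathcal W$ then contributes $o(\gamma_T)$ to the Bayes risk. Letting $\eta\to0$ proves Theorem 4.4. ∎

## 7 Computation of the constant

Formula (A.3) with $m=1$ and $\zeta=\varepsilon\xi$ gives
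$$\dot\rho_0[\mathsf e\,e^{i\xi\cdot x}]=\varepsilon e^{i\xi\cdot x}\int_0^1e^{-t(1-t)|\zeta|^2/2+it\zeta\cdot z}\,\mathsf e\cdot(z-it\zeta)\,dt.\tag{7.1}$$
For two vectors $\mathsf e,\mathsf e'$, the $L_2(\varphi)$ inner product of these integrals is
$$\int_0^1\!\!\int_0^1\big(\mathsf e\cdot\mathsf e'+st(\mathsf e\cdot\zeta)(\mathsf e'\cdot\zeta)\big)e^{-|\zeta|^2(s+t-2st)/2}\,ds\,dt.$$
So $\mathbf J_0$ is diagonal. According to the direction of $\mathsf e_a$,
$$(\mathbf J_0)_{aa}=q_a^{-2}I_{\parallel}(\Delta|\xi_a|^2)\quad\text{or}\quad q_a^{-2}I_{\perp}(\Delta|\xi_a|^2).\tag{7.2}$$
These entries are bounded above and away from zero.

**Proof of Theorem 4.5.** Put $\bar v(\xi)=\frac12\sum_{\xi_a=\pm\xi}v_a(S)$. It suffices to show that $\bar v(\xi)/\Psi(\xi)\to1$ along every sequence with $|\xi|\to\infty$, and with $\Delta\to0$ in case (a). Indeed, both minima are then attained at $\omega$ of the order given by (4.2), and the sum in (4.1) is a Riemann sum for the integral in (4.3).

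Pass to the complex basis $\mathsf e\,e^{i\xi\cdot x}$. There $\bar v(\xi)$ is the trace of the diagonal block of $\mathbf J_S^{-1}$ at $\xi$, weighted by $q^{-2}$. Index the frequencies as $\xi+\eta$. Along a subsequence, $\xi/|\xi|$ converges. Since the trace does not depend on the frames, we may choose them to converge to one common frame for every fixed $\eta$.

Suppose the entries of the reindexed $\mathbf J_S$ converge to those of a block Toeplitz matrix with symbol $\Sigma(x)$. The off-diagonal decay proved in Section A.2 makes the convergence strong. By Theorem 4.1 the inverses converge strongly too. So the central block of the inverse tends to $\int\Sigma(x)^{-1}dx$. It remains to find $\Sigma$.

*Case (a).* By Lemma 5.1 we may replace $\rho_S$ by $1$ and $f_{a,S}$ by $f_{a,0}$. Replacing $\xi$ by $\xi+\eta$ changes $\zeta$ by $O(\varepsilon)$ and $\mathsf e$ by $o(1)$, while $\mathsf e\cdot\zeta$ remains either $0$ or $|\zeta|$. Differentiation shows that the integral in (7.1), divided by $q$, then changes by $o(1)(1+|z|)^2$. Thus, along a further subsequence, $\Sigma(x)$ is $\mu_S(x)$ times the limit of the diagonal block (7.2). This gives (a).

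*Case (b).* For $h(u)=\mathsf e\,e^{i\xi\cdot u}$, Duhamel's formula reads
$$\dot p(x,y)=\int_0^\Delta\!\!\int p_t(x,u)\,h(u)\cdot\nabla_up_{\Delta-t}(u,y)\,du\,dt.$$
On the half $t>\Delta/2$, move the derivative off $p_{\Delta-t}$ by integration by parts. For smooth $S$, derivatives of $p_t(x,y)$ of order $j$ are bounded by $Ct^{-(d+j)/2}e^{-c|x-y|^2/t}$ (Friedman, 1964). Four further integrations by parts therefore bound the inner integral by
$$C(1+|\mathsf e\cdot\xi|)\big(1+|\xi|^2\min(t,\Delta-t)\big)^{-2}.$$
Substitute $t=s/|\xi|^2$ in the first half and $\Delta-t=s/|\xi|^2$ in the second. The rescaled short-time densities tend to $\varphi$ by Lemma 5.1, and $\int_0^\infty e^{-s/2}ds=2$. Dominated convergence gives
$$\tfrac12|\xi|^2\dot p=e^{i\xi\cdot x}\,\mathsf e\cdot\nabla_xp-e^{i\xi\cdot y}\big(\mathsf e\cdot\nabla_yp+i(\mathsf e\cdot\xi)p\big)+o(1+|\mathsf e\cdot\xi|).$$

Lemma 5.1 allows passage to the limit in the entries of $\mathbf J_S$. Terms containing $e^{i\xi\cdot(x-y)}$ vanish by the Riemann–Lebesgue lemma. For a parallel coordinate $s\in\mathbb C$ and a perpendicular vector $w$, the quadratic form of $\Sigma(x)$ is therefore
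$$4\mu_S(x)\Big[\Delta\,\mathbf E\big(|w\cdot\nabla_x\ln p|^2\mid X_0=x\big)+\mathbf E\big(|is+\varepsilon w\cdot\nabla_y\ln p|^2\mid X_\Delta=x\big)\Big].$$
For $d=1$ this gives $\Sigma=4\mu_S$, and $q^{-2}\sim\Delta\xi^2$.

For $d\ge2$, minimizing over $s$ shows that the perpendicular block of $\Sigma^{-1}$ is $(4\Delta\mu_S\Gamma_\xi)^{-1}$, taken in the limiting direction of $\xi$. Its weight is $q^{-2}\sim\Delta^2|\xi|^4$. The parallel coordinate contributes only $O(|\xi|^2)$. This gives (b). ∎

**Proof of Corollary 4.6.** Pass to a subsequence on which $\Delta T^{2/(2k+d)}\to b\in[0,\infty]$. If $b=\infty$, the two orders differ by (4.2). Otherwise rescale $\omega$ by $T^{1/(2k+d)}$ in (4.3). For $b=0$ this gives $\gamma_T\sim\gamma_T^0$.

The integral in (7.1) is a conditional expectation of a variable with second moment one, so $I_\parallel,I_\perp\le1$. Both functions are analytic and nonconstant, so these inequalities are strict almost everywhere. For $b>0$ the limiting minimum is therefore strictly larger. ∎

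## 8 Conclusions

For the model (1.1), one adaptive procedure attains the exact minimax risk over the whole range of sampling steps. The heteroscedastic regression constant (1.2), with its multidimensional version, is correct precisely when $\Delta=o(T^{-2/(2k+d)})$. At the threshold the constant changes, and beyond it the rate changes. The gradient part of the drift then loses one derivative and the divergence-free part loses two.

The proofs use periodicity, the identity diffusion matrix and $k>2+d/2$. We make no claim about computational efficiency. For large steps it is essential that $X$ is observed in $\mathbb R^d$: modulo $\mathbb Z^d$, the constant drifts $0$ and $(1/\Delta,0,\dots,0)$ generate the same law of the sample.

## 9 Proofs

### 9.1 Proof of Theorem 4.1

Recovering coefficients from solutions with independent gradients is a known principle for elliptic equations (Bal, Uhlmann, 2013). We need solutions that can be read off from $P_\Delta$.

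For $\theta\in\mathbb R^d$, apply the Krein–Rutman theorem to $e^{-\theta\cdot x}\mathcal Le^{\theta\cdot x}$ on the torus. It gives $\lambda\in\mathbb R$ and $\psi=e^w$ such that $\mathcal L\psi=\lambda\psi$ and $w-\theta\cdot x$ is periodic. By Schauder theory $w\in C^{4,\alpha}$ locally, and
$$\tfrac12\nabla^2w+\tfrac12|\nabla w|^2+S\cdot\nabla w=\lambda.\tag{9.1}$$
We claim that
$$\|\nabla w-\theta\|_\infty\le C\sqrt{1+|\theta|}.\tag{9.2}$$

We use the classical semiconvexity argument for Hamilton–Jacobi equations. Put $M=\|\nabla w\|_\infty$ and $w_i=\partial_iw$. Differentiating (9.1) twice gives
$$\tfrac12\nabla^2w_{ii}+(S+\nabla w)\cdot\nabla w_{ii}+|\nabla w_i|^2+2\partial_iS\cdot\nabla w_i+\partial_i^2S\cdot\nabla w=0.$$
At a minimum of the periodic function $w_{ii}$, this implies $|\nabla w_i|^2\le C|\nabla w_i|+CM$. Hence $w_{ii}\ge-C\sqrt{1+M}$ everywhere.

On each line parallel to the $i$-th axis, $w_i-\theta_i$ is periodic with mean zero. It thus has a zero within distance one on either side of every point. It follows that $|w_i-\theta_i|\le C\sqrt{1+M}$. In particular $M\le|\theta|+C\sqrt{1+M}$, which proves (9.2).

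Take $\theta$ equal to a large constant times each coordinate vector in turn. We obtain $w^1,\dots,w^d$ whose gradient matrix is invertible everywhere. By (9.2) and elliptic regularity, this matrix and its inverse are bounded in $C^{2,\alpha}$, uniformly over $\mathcal K$. The corresponding eigenvalues are bounded as well.

**(i)** Suppose $S$ and $S'$ have the same $P_\Delta$. On the torus, $e^{-\theta\cdot x}P_\Delta e^{\theta\cdot x}$ has a positive continuous kernel, so its positive eigenfunction is unique up to a factor. The two drifts therefore have the same $\nabla w$ and the same real $\lambda$. Subtracting their equations (9.1) gives $(S-S')\cdot\nabla w^i=0$ for every $i$. Thus $S=S'$.

**(ii)** The upper bound follows from (5.1). By (5.2),
$$|||\mathbf J_S-\mathbf J(S,0,0)|||\le C\varepsilon^c,$$
while $\mathbf J(S,0,0)\ge(\min\mu_S)\mathbf J_0\ge c$ by (7.2). This proves the lower bound for $\Delta\le\Delta_0$, with some $\Delta_0>0$.

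Now let $\Delta_0\le\Delta\le\bar\Delta$. We must show that
$$\|h\|_{H^{-2}}^2+\|\operatorname{div}h\|_{H^{-2}}^2\le C\,\mathbf I_S(h),\tag{9.3}$$
since the left side is comparable to $\sum q_a^2h_a^2$.

Let $Q=\int_0^\Delta P_t\,dt$. For periodic $u\in H^2$,
$$Q\Big(\frac1\Delta\int u\mu_S-\sum_{j\ge0}P_{j\Delta}\mathcal Lu\Big)=u,\qquad Q^*\Big(\frac{\mu_S}\Delta\int u-\sum_{j\ge0}P^*_{j\Delta}\mathcal L^*u\Big)=u.$$
Adjoints refer to Lebesgue measure on the torus. By (3.2), both expressions in parentheses have $L_2$ norm at most $C\|u\|_{H^2}$. Duality gives
$$\|G\|_{H^{-2}}\le C\min(\|QG\|,\|Q^*G\|).\tag{9.4}$$
The same holds for the operator $\tilde Q$ built from the drift $S+\nabla w$, where $w=w^i$. The generator of that drift is $\psi^{-1}(\mathcal L-\lambda)\psi$.

Duhamel's formula, applied to $\psi$ and to $\mu_S$, gives
$$\tilde Q(h\cdot\nabla w)(x)=e^{-\lambda\Delta}\int\dot\rho_S[h](x,z)\,\frac{\psi(x+\varepsilon z)}{\psi(x)}\,\varphi(z)\,dz,$$
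$$-Q^*\operatorname{div}(\mu_Sh)(y)=\int\mu_S(y-\varepsilon z)\,\dot\rho_S[h](y-\varepsilon z,z)\,\varphi(z)\,dz.$$
By the Cauchy–Schwarz inequality and Lemma 5.1, both right sides have squared $L_2$ norm at most $C\mathbf I_S(h)$. So (9.4) bounds the squared $H^{-2}$ norms of all $h\cdot\nabla w^i$ and of $\operatorname{div}(\mu_Sh)$ by $C\mathbf I_S(h)$.

Multiplication by a $C^2$ function is bounded on $H^{-2}$. Inverting the gradient matrix therefore bounds $h$. The identity $\operatorname{div}h=\mu_S^{-1}(\operatorname{div}(\mu_Sh)-h\cdot\nabla\mu_S)$ then gives (9.3). ∎

### 9.2 Proof of Lemma 5.4

For bounded periodic $G$, let $A(G)$ be the average of $G(X_{(j-1)\Delta})$ over $E$, minus $\int G\mu_S$. For any starting point,
$$|\mathbf EA(G)|\le C\|G\|_\infty/\tau,\qquad\|A(G)\|_{(p)}\le C_p\|G\|_\infty/\sqrt\tau.\tag{9.5}$$
The first bound follows by summing (3.2). For the second, reveal the path one time unit at a time. By (3.2), the resulting Doob martingale has $O(\tau)$ increments, each at most $C\|G\|_\infty/\tau$. Azuma's inequality applies.

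Write $g_a=g_{a,\tilde S}$, $h=S-\tilde S$ and $\bar g_a(x)=\int g_a\rho_S\varphi\,dz$. We have $\int g_a\rho_{\tilde S}\varphi\,dz=0$. Lemmas 5.1 and 5.3 and (3.1) give
$$|g_a|\le e^{C(1+|z|)},\qquad\|\bar g_a\|_\infty\le C\varepsilon\delta^c.$$
Set
$$\beta_a=\frac1\varepsilon\int\bar g_a\mu_S-q_ah_a,\qquad R_a=\frac{A(\bar g_a)}\varepsilon,\qquad M_a=\frac1{\varepsilon|E|}\sum_{j\in E}(g_a-\bar g_a)(X_{(j-1)\Delta},Z_j).$$
The bound on $R_a$ follows from (9.5). Since $\rho_S-\rho_{\tilde S}=\varepsilon\sum_bq_bh_b\int_0^1f_{b,\tilde S+th}\,dt$,
$$\beta=\mathbf J_{\tilde S}^{-1}\int_0^1\big[\mathbf J(S,\tilde S,\tilde S+th)-\mathbf J_{\tilde S}\big]\,dt\ (q_bh_b)_b.$$
Lemmas 5.2 and 5.3 and (3.1) yield $|\beta_a|\le C\delta^{1+c}$.

Let $G(x)=\int(\sum u_ag_a)^2\rho_S\varphi\,dz$. Then $\|G\|_\infty\le CN$, and replacing $\mu_S\rho_S$ by $\mu_{\tilde S}\rho_{\tilde S}$ shows that
$$\int G\mu_S\le u^\top\mathbf J_{\tilde S}^{-1}u+CN\delta^c.$$
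For $N=1$, this bound, (9.5) and (5.2) give (5.3).

For general $N$, Rosenthal's martingale inequality (Hall, Heyde, 1980, Theorem 2.12) bounds the left side of (5.4) by
$$C_p\tau^{-1/2}\Big(\Big\|\int G\mu_S+A(G)\Big\|_{(p/2)}^{1/2}+\sqrt N\,|E|^{1/p-1/2}\Big).$$
Now use (9.5) and $|E|\ge\tau/\bar\Delta$. ∎

### 9.3 Proof of Lemma 5.5

By Itô's formula, the conditional mean of $F_l$ given $x$ is
$$e^{i\xi\cdot x}\,\frac1\Delta\int_0^\Delta\mathbf E_x\big[(i\eta\cdot S(X_t)-|\eta|^2/2)\,e^{i\eta\cdot(X_t-x)}\big]\,dt.$$
It is bounded uniformly in $S$ and $\Delta$. This formula also shows that $m_l$ extends continuously to $\mathcal K\times[0,\bar\Delta]$.

For each $\Delta$ the numbers $m_l$ determine $S$. At $\Delta=0$ they determine the functions $\mu_S(i\eta\cdot S-|\eta|^2/2)$, which is enough. For $\Delta>0$ they determine $\mu_S(x)(\mathbf E_xe^{i\eta\cdot(X_\Delta-x)}-1)$. Letting $|\eta|\to\infty$ recovers $\mu_S$. We then recover $P_\Delta$, and Theorem 4.1(i) applies.

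By compactness, the distance used in Step 1 is bounded away from zero on pairs with $|S-S'|_{\mathcal A}\ge\delta$, uniformly in $\Delta$, for every fixed $\delta>0$. Since $|F_l|\le|\eta||z|/\varepsilon$, Rosenthal's inequality and (9.5) give
$$\|\hat m_l-m_l(S,\Delta)\|_{(p)}\le C_{l,p}LT^{-1/2}.$$
Put $\delta_i=\|S^{(i)}-S\|_*$. It follows that $\mathbf P(\delta_0>\delta)=O(T^{-A})$ for all fixed $\delta,A>0$.

Step 2 involves $O(T^d)$ coefficients. The other coefficients of elements of $\mathcal K$ are $O(T^{-2})$. Apply Lemma 5.4 with $N=1$ and large $p$, and take a union bound. With probability $1-O(T^{-A})$,
$$\delta_i\le C\delta_{i-1}^{1+c}+CT^{(\nu-1)/2},\qquad1\le i\le L.$$
Choose $\delta$ so that $C\delta^c\le e^{-1}$. On $\{\delta_0\le\delta\}$, induction gives $\delta_L\le e^{-L}\delta+CT^{(\nu-1)/2}$ for large $T$. ∎

## Appendix

### A.1 Iterated integrals given the endpoint

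For $\zeta_1,\dots,\zeta_m\in\mathbb R^d$ and $c_1,\dots,c_m\in\mathbb C^d$, let
$$K(z)=\mathbf E\Big[\int_{0<t_1<\dots<t_m<1}\prod_{l=1}^me^{i\zeta_l\cdot W_{t_l}}\,c_l\cdot dW_{t_l}\ \Big|\ W_1=z\Big].$$

**Lemma A.1.** *For every $R\ge1$ there is $C_R$, independent of $m$, the $\zeta_l$ and the $c_l$, such that*
$$|K(z)|\le R^{-m}e^{C_R(1+|z|)}\prod_l|c_l|.\tag{A.1}$$
*For each $j$, with $B=\sum_{l\ne j}|\zeta_l|$, we also have*
$$|K(z)|\le R^{-m}e^{C_R(1+|z|)}(1+B)^2\,\frac{|c_j|+|c_j\cdot\zeta_j|}{\langle\zeta_j\rangle^2}\prod_{l\ne j}|c_l|.\tag{A.2}$$

*Proof.* Put $t_0=0$ and $t_{m+1}=1$. For $0\le l\le m$ let $\tau_l=t_{l+1}-t_l$ and $\sigma_l=\zeta_{l+1}+\dots+\zeta_m$. Repeated use of Itô's formula gives
$$\int K(z)e^{i\eta\cdot z}\varphi(z)\,dz=\int\prod_{l=1}^mic_l\cdot(\eta+\sigma_l)\ \exp\Big(-\frac12\sum_{l=0}^m\tau_l|\eta+\sigma_l|^2\Big)dt,$$
where $dt$ denotes integration over the simplex.

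Set $\bar\sigma=\sum\tau_l\sigma_l=\sum t_l\zeta_l$, $w_l=\sigma_l-\bar\sigma$ and $U=\sum\tau_l|w_l|^2$. The sum in the exponent equals $|\eta+\bar\sigma|^2+U$. If $Y,Y'$ are independent standard Gaussian vectors, then $\mathbf EF(u+Y'+iY)=F(u)$ for every polynomial $F$. Comparing Fourier transforms therefore gives
$$K(z)=\int e^{-U/2+i\bar\sigma\cdot z}\ \mathbf E\prod_{l=1}^mc_l\cdot(z+iY+iw_l)\,dt.\tag{A.3}$$

Put $y=|z|+|Y|$. Since $|w_l|e^{-\tau_l|w_l|^2/4}\le\tau_l^{-1/2}$,
$$|K(z)|\le\mathbf E\int e^{-U/4}\prod_{l=1}^m|c_l|\,(y+\tau_l^{-1/2})\,dt.$$
Any $m$ of the $m+1$ gaps $\tau_l$ can serve as coordinates. Put $H=2Ry+4\pi R^2$. Insert the factor $e^H\prod e^{-H\tau_l}\ge1$, with the product over these coordinates, and extend the integration to $(0,\infty)^m$. Because
$$\int_0^\infty(y+\tau^{-1/2})e^{-H\tau}d\tau\le1/R,$$
we obtain (A.1).

If $|\zeta_j|\le2(1+B)$, then (A.2) follows from (A.1). Otherwise
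$$U=\sum_{l<l'}\tau_l\tau_{l'}|\sigma_l-\sigma_{l'}|^2\ge t_j(1-t_j)|\zeta_j|^2/4,$$
so $e^{-U/4}\le\exp(-\min(t_j,1-t_j)|\zeta_j|^2/32)$. There are three cases.

1. *The region $t_j\le1/2$.* Some $l\ge j$ has $\tau_l\ge1/(2m)$. Bound its factor by $y+\sqrt{2m}$ and use the other gaps as coordinates. Since $t_j\ge\tau_0$, integration in $\tau_0$ gives $32/|\zeta_j|^2$. Then sum over $l$.
2. *The region $t_j>1/2$, with $j<m$.* Here $1-t_j\ge\tau_{m-1}+\tau_m$. Integration in each of these two gaps gives $C(1+y)/|\zeta_j|$.
3. *The region $t_j>1/2$, with $j=m$.* Here $w_m=-\sum t_l\zeta_l$. Bound the last factor of (A.3) directly by $(y+B)|c_m|+|c_m\cdot\zeta_m|$. Integration in $\tau_m$ gives $32/|\zeta_m|^2$.

In each case the remaining gaps are treated as before. Polynomial factors in $m$ and $y$ are absorbed by enlarging $R$ and $C_R$. ∎

### A.2 Proof of Lemmas 5.1 and 5.2

By Girsanov's theorem, $\rho_S(x,z)$ is the conditional expectation, given $W_1=z$, of the stochastic exponential of $\varepsilon\int_0^1S(x+\varepsilon W_t)\cdot dW_t$. Write $S=\sum c(\xi)e^{i\xi\cdot x}$. Expansion in iterated integrals gives
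$$\rho_S(x,z)=1+\sum_{m\ge1}\varepsilon^m\sum_{\xi_1,\dots,\xi_m}e^{i(\xi_1+\dots+\xi_m)\cdot x}K(z),\tag{A.4}$$
where $K$ is formed with $\zeta_l=\varepsilon\xi_l$ and $c_l=c(\xi_l)$. By (A.1), the series converges absolutely and can be differentiated term by term in $S$.

Since $H^{k_0}$ is an algebra, (A.1) with large $R$ gives $\|\rho_S(\cdot,z)\|_{H^{k_0}}\le e^{C(1+|z|)}$. Jensen's inequality and (A.3) with $m=1$ give $\ln\rho_S\ge-C(1+|z|)$. The usual composition estimate bounds $\|1/f\|_{H^{k_0}}$ by a polynomial in $\|f\|_{H^{k_0}}$ and $\|1/f\|_\infty$. Hence
$$\|\mu_{U_1}/\rho_{U_2}(\cdot,z)\|_{H^{k_0}}\le e^{C(1+|z|)}.\tag{A.5}$$

Differentiate (A.4) in the direction $\mathsf e_ae^{\pm i\xi_a\cdot x}$, and apply (A.2) at the differentiated position $j$. We use
$$\frac{1+\varepsilon|\mathsf e_a\cdot\xi_a|}{\langle\varepsilon\xi_a\rangle^2}\le2q_a,\qquad(1+B)^2\Big\langle\sum_{l\ne j}\xi_l\Big\rangle^\alpha\le\prod_{l\ne j}C\langle\xi_l\rangle^{2+\alpha}.$$
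It follows that $f_{a,S}=\sum_\pm e^{\pm i\xi_a\cdot x}G_a^\pm(x,z)$, where the Fourier coefficients of $G_a^\pm(\cdot,z)$ have a majorant $\varkappa_S(\eta,z)$ that does not depend on $a$ and satisfies
$$\sum_\eta\langle\eta\rangle^\alpha\varkappa_S(\eta,z)\le e^{C(1+|z|)}.\tag{A.6}$$
In the series for both $\rho_S$ and $f_{a,S}$, each factor $c(\xi_l)$ comes with a factor $\varepsilon$. Replacing these factors one at a time gives the Lipschitz bound. This proves Lemma 5.1.

In the complex basis, the entry of $\mathbf J(U)$ at frequencies $\xi,\xi'$ is the $\varphi$-integral of a Fourier coefficient, at $\xi-\xi'$, of a product of three functions. Two of these satisfy (A.6) and the third satisfies (A.5). Weighted $\ell_1$ is a convolution algebra, so the entry is at most $\varkappa(\xi-\xi')$, where $\sum\langle\eta\rangle^\alpha\varkappa(\eta)\le C$. Symmetrizing $\varkappa$ and returning to the real basis gives (5.1).

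Let $\delta$ be the expression in parentheses in (5.2). By Lemma 5.1, each entry of $\mathbf J(U)-\mathbf J(U')$ is at most $C\delta$ in absolute value. By (5.1), its absolute row and column sums are at most $C(M^d\delta+M^{-\alpha})$ for every $M\ge1$. Optimizing in $M$ proves (5.2). ∎

### A.3 Proof of Lemma 5.3

We follow the commutator argument of Sjöstrand, 1995. Write $\mathbf J=\mathbf J_S$. For large $M$, let $\chi_a$ be multiplication by $(1-\operatorname{dist}(a,\cdot)/M)_+$. For $u\in\ell_2$ put $\mathcal N(u)=\sup_a\|\chi_au\|_2$. By a covering argument, the $\ell_2$ norm of $u$ on any ball of radius $M$ is at most $C\mathcal N(u)$.

Decompose the commutator $[\mathbf J,\chi_a]$ according to $\eta=\xi_b\pm\xi_{b'}$, using (5.1). For fixed $\eta$ its entries are at most $\varkappa(\eta)(|\eta|/M)^\alpha$. There are boundedly many in each row and column, and they involve only coordinates of $u$ in three balls of radius $M$. Summing over $\eta$ gives
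$$\|[\mathbf J,\chi_a]u\|_2\le CM^{-\alpha}\mathcal N(u).\tag{A.7}$$

Since $\mathbf J\ge c$, we get $c\,\mathcal N(u)\le\mathcal N(\mathbf Ju)+CM^{-\alpha}\mathcal N(u)$. For one sufficiently large $M$ this implies $\|u\|_\infty\le C\|\mathbf Ju\|_\infty$. Take $\mathbf Ju$ to be a finitely supported sequence of signs. This bounds the absolute row sums of the symmetric matrix $\mathbf J^{-1}$.

Finally, let $u$ be the $a$-th column of $\mathbf J^{-1}$. Completing the square shows that
$$(\mathbf J^{-1})_{aa}-(\mathbf J_B^{-1})_{aa}=\min_{w\in\ell_2(B)}(u-w)^\top\mathbf J(u-w).$$
Take $w=\chi_au$. Then $\mathbf J(w-u)=[\mathbf J,\chi_a]u$, and (A.7) bounds the right side by $CM^{-2\alpha}$. ∎
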